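\documentclass[10pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\RP}{{\mathbb{RP}}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\pisys}{\pi-sys}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Systolic freedom with arbitrary coefficients]
{Volume, graphs of large girth, and systolic freedom with arbitrary
coefficients}
\author{Claude}
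\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every compact smooth manifold of dimension $n\ge 3$ is
systolically free in all dimensions $2\le m\le n-1$, and over all
coefficients, at once. Namely, it carries metrics of arbitrarily small
volume in which every $m$-cycle, with any constant or local
coefficients, bounds as soon as its support has less than unit
$m$-volume. More precisely, any metric can be replaced by one whose
higher systoles are all as large as we please, with no loss in the
homotopy $1$-systole and an arbitrarily small gain in volume. In
particular, $\CP^2$ is $2$-systolically free over $\Z_2$, and $\RP^3$
is $(1,2)$-systolically free over $\Z_2$. The same results hold for
finite polyhedra.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The aim of this paper is to settle the problem of systolic freedom for
homology with arbitrary coefficients. The basic result (proved in
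\S\ref{sec:proofs}) reads as follows.

\begin{theorem}
\label{thm:free}
Let $X$ be a compact smooth manifold of dimension $n\ge 3$. Then $X$
carries metrics of arbitrarily small volume with the following
property. For every $m$ with $2\le m\le n-1$, and every constant or
local system of coefficients, each $m$-cycle whose support has less
than unit $m$-volume is null-homologous in $X$.
\end{theorem}

Thus $X$ is $m$-systolically free over $\Z$, torsion classes included,
over $\Z_2$, and over every other group. A single sequence of metrics
serves all $m$ and all coefficients. M.~Katz and A.~Suciu \cite{KS}
proved the case of orientable $4$-manifolds, with $m=2$ and integer
coefficients. In \cite{KS2} they treated all $n$, for one $m$ at a
time, but only modulo torsion.

\begin{remark}
Over $\Z_2$, the theorem gives a positive answer to the question posed
in \cite[\S7]{KS2}. Its simplest unresolved instance, singled out both
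there and by M.~Freedman \cite{Fr}, was $\CP^2$. We find that $\CP^2$
has metrics of arbitrarily small volume in which every closed surface
of area less than $1$, orientable or not, bounds modulo~$2$. The
theorem also answers Question~2.4 of \cite{K}, which asks whether
freedom can be achieved in several dimensions simultaneously.
\end{remark}

The theorem is false for $m=1$, by M.~Gromov's inequality
$\pisys_1^n\le C_n\vol$ for essential manifolds \cite{G1}. Here
$\pisys_1$ is the length of a shortest non-contractible loop. One may
still ask whether the volume bounds a higher systole once the
$1$-systole is kept away from zero. Our main theorem says that it never
does, even for metrics which are almost extremal in Gromov's
inequality.

\begin{theorem}
\label{thm:main}
Let $X$ be a compact connected smooth manifold (respectively, a finite
connected simplicial complex) of dimension $n\ge 3$, with a smooth
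(respectively, piecewise smooth) metric $g_0$. For all $\eps,L>0$ there
is a metric $g$ of the same kind on $X$ such that:
\begin{enumerate}
\item[(a)] $\vol_n(g)\le \vol_n(g_0)+\eps$;
\item[(b)] $\pisys_1(g)\ge\pisys_1(g_0)$;
\item[(c)] for $2\le m\le n-1$, every compact set $S\subset X$ with
$\vol_m(S)<L$ has a neighborhood $U$ such that the maps
$H_m(U;A)\to H_m(X;A)$ and $H^m(X;A)\to H^m(U;A)$ are zero for every
local system $A$ on $X$.
\end{enumerate}
\end{theorem}

Here $\vol_m$ is $m$-dimensional Hausdorff measure. Let $\sys_m(g;A)$
be the infimum of the $m$-volumes of the supports of cycles which are
non-zero in $H_m(X;A)$. It is infinite if there are no such cycles. For
$A=\Z$ or $\Z_2$, it is no larger than the usual systole, which counts
multiplicities.

\begin{corollary}
\label{cor:products}
Let $X$ be as in Theorem~\ref{thm:main}, and let $n=k_1+\dots+k_r$,
where $1\le k_i\le n-1$ and not all $k_i$ equal $1$. Then, for any
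coefficient systems $A_i$,
\[
\inf_g\frac{\vol_n(g)}{\sys_{k_1}(g;A_1)\cdots\sys_{k_r}(g;A_r)}=0.
\]
\end{corollary}

\begin{remark}
In particular, $\RP^3$ is $(1,2)$-systolically free over $\Z_2$. This
question goes back to \cite{BeK}; see \cite[Remark~2.1]{KS2}.
H.~Alpert, A.~Balitskiy and L.~Guth \cite{ABG} proved that
$\sys_1\cdot\sys_{n-1}\le c(n,\eps)\vol^{1+\eps}$ over $\Z_2$, for
closed manifolds of bounded local geometry with $H_1(X;\Z_2)\ne0$. They
asked whether the assumption $\sys_1\ge2$ can replace bounded geometry.
It cannot: apply Theorem~\ref{thm:main} to larger and larger multiples
of a fixed metric, letting $L$ grow fast.
\end{remark}

Small sets are also inessential in the sense of homotopy, so that
freedom extends to the absolute systoles of \cite{G3}.

\begin{corollary}
\label{cor:absolute}
In the metric $g$ of Theorem~\ref{thm:main}, every compact set $S$ with
$\vol_m(S)<L$ can be deformed into the $(m-1)$-skeleton of $X$,
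provided $3\le m\le n-1$. If $X$ is simply connected, this holds for
$m=2$ as well.
\end{corollary}

We do not know whether this homotopical refinement can be achieved for
$m=2$ and an arbitrary fundamental group.

Here is the plan of the paper. In \S\ref{sec:history}, we review
earlier work, fix definitions, and state three lemmas on transferring
metrics. In \S\ref{sec:robust}, we construct complexes of small volume
which survive the removal of many cells. In \S\ref{sec:cost}, we use
them to show that a systole of size $t$ costs only $o(t)$ in volume. In
\S\ref{sec:doubling}, we deduce that it costs nothing. The results
stated above are proved in \S\ref{sec:proofs}. Appendices
\ref{sec:ext} and \ref{sec:pull} contain the proofs of the transfer
lemmas, and Appendix~\ref{sec:graphs} supplies the graphs we need.

\section{History and definitions}
\label{sec:history}

\subsection{Earlier work}
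The first systolically free metrics were found by Gromov on
$S^1\times S^3$, see \cite{G3}. Freedom over the integers was then
developed in \cite{BeK,BaK,BKS,KS}. The most general results are
\cite{KS2}, for a single systole modulo torsion, and I.~Babenko's
theorem \cite{Ba2}, for a pair of complementary dimensions in a
polyhedron. Katz \cite{K} handled two adjacent such pairs at once,
under topological restrictions. These lower bounds come from
calibration by differential forms, which does not detect torsion.

Over $\Z_2$, Freedman \cite{Fr} proved the $(1,2)$-freedom of
$S^1\times S^2$, and deduced the $2$-freedom of $S^2\times S^2$.
L.~Chen \cite{Ch} adapted the method to $\RP^3\#\RP^3$. There are also
examples of bounded local geometry \cite{FH,FL}, on manifolds which
vary along the sequence. Our metrics live on a prescribed manifold, and
we make no claim about their curvature.

We take from Freedman the idea of combining expansion with the absence
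of short loops. The extension and pullback of metrics are due to
Babenko \cite{Ba}, see also \cite{BaK,KS}. For the $1$-systole, the
reduction to a question about homology classes appears in
\cite{G1,Br,BB}. The new ingredients are
\S\S\ref{sec:robust}--\ref{sec:doubling}.

\subsection{Idea of proof}
Consider $S^1\times S^2$. Take a graph with $O(d)$ edges, mapped to the
circle, which still carries the fundamental class of the circle after
any $d-1$ edges are removed. Give its edges a small length $\delta$. If
the girth is large, there are no short loops. Now thicken each edge to
a tube whose cross-section has area $1/d$. An essential surface must
cut at least $d$ tubes, so its area is at least $1$, while the total
volume is $O(\delta)$.

In general, the graph is replaced by a complex of dimension $n-m$, and
the cross-sections by $m$-spheres in an Eilenberg-MacLane space. The
junctions between the tubes then have non-negligible volume, unless the
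required systole $t$ is very small. The diagonal map shows that the
least volume needed is subadditive in $t$, so that small $t$ is enough.

\subsection{Metrics and classes}
A \emph{polyhedron} is a finite CW-complex whose cells are convex
polytopes, with faces attached to cells by affine isomorphisms. It can
be subdivided into a simplicial complex. A \emph{cell metric} assigns a
smooth Riemannian metric to each of these closed polytopes, with
\emph{no} compatibility required along faces. Subdivisions inherit cell
metrics by restriction. We let $\vol_j(S)$ be the sum, over all open
cells $\tau$, of the $j$-dimensional Hausdorff measures of $S\cap\tau$.

It is convenient to treat all dimensions together. For $j\ge2$, a
\emph{$j$-class} on a space $Y$ is an element of $H^j(Y;A)$, for some
local system $A$. A \emph{$1$-class} is a covering space of $Y$; it is
said to vanish where it is trivial. A class \emph{vanishes near} a
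compact set if it vanishes on some neighborhood of it. We often keep
the same name for a class and its pullbacks.

\begin{definition}
The \emph{systole} of a $j$-class $u$, on a polyhedron with a cell
metric, is the infimum of $\vol_j(S)$ over all compact sets $S$ near
which $u$ does not vanish.
\end{definition}

We use the following fact repeatedly.
\begin{itemize}
\item[$(*)$] Suppose a $j$-class $u$ on a polyhedron $Y$ vanishes near
$S'$, and a compact set $S$ can be deformed in $Y$ into
$S'\cup Y^{(j-1)}$. Then $u$ vanishes near $S$.
\end{itemize}
Indeed, $u$ vanishes on a polyhedral neighborhood $U$ of $S'$. It then
vanishes on $U\cup Y^{(j-1)}$, which is obtained by adding cells of
dimension less than $j$, and hence near this set. The deformation
extends to a neighborhood of $S$, because $Y$ is an absolute
neighborhood retract.

\begin{lemma}
\label{lem:cover}
For a piecewise smooth metric on $X$, the systole of the universal
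covering equals $\pisys_1$.
\end{lemma}

\begin{proof}
The covering is non-trivial over the image of a non-contractible loop.
Conversely, let $\vol_1(S)<\pisys_1$. Cover $S$ by finitely many open
sets $U_i$ whose diameters add up to less than $\pisys_1$. Take them so
small that each $U_i$, together with the shortest paths between its
points, lies in a simply connected set. A loop in $\bigcup U_i$ is
homotopic to a polygon, each side of which is a shortest path between
two points of some $U_i$. If two sides belong to the same $U_i$, the
polygon splits into two polygons with fewer sides. If none do, it is
shorter than $\pisys_1$. By induction, the loop is contractible in $X$.
\end{proof}

\subsection{Geometric cycles}
Fix $X$ as in Theorem~\ref{thm:main}, smoothly triangulated if it is a
manifold, and put $\pi=\pi_1(X)$. A \emph{$\pi$-space} is a connected
CW-complex $B$ with an identification $\pi_1(B)=\pi$. Maps of
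$\pi$-spaces are required to induce the identity of $\pi$. For a space
$Y$ mapped to $B$, we write $\wt Y$ for the induced $\pi$-covering.

Let $N=H^n_c(\wt X;\Z)$ be the top cohomology with finite supports.
This $\pi$-module is generated, as a group, by the classes $\sigma^*$
dual to the oriented $n$-simplices of $\wt X$. Let $|\cdot|$ be the
corresponding word norm, which is $\pi$-invariant. Choosing a lift
$\wt\sigma$ of each $n$-simplex $\sigma$ of $X$, we define
\[
[X]=\sum\nolimits_\sigma\wt\sigma\otimes\wt\sigma^*\in C_n(X;N).
\]
This is a cycle, since the coefficients of its boundary are
coboundaries. If $X$ is a closed manifold, then $N$ is $\Z$ twisted by
the orientation, and $[X]$ is the usual fundamental class.

\begin{definition}
A \emph{geometric cycle} in a $\pi$-space $B$ is a polyhedron $Z$,
together with a map to $B$, a cell metric, and a cellular $n$-cycle
$z=\sum_\tau\wt\tau\otimes z_\tau$ with coefficients in $N$. It
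represents a class in $H_n(B;N)$, and its \emph{mass} is
$\sum_\tau|z_\tau|\vol_n(\tau)$.
\end{definition}

\begin{definition}
Let $Y$ and $Z$ be polyhedra with cell metrics, both mapped to a space
$B$. We write $Y\succeq_L Z$ \emph{over $B$} if the following holds.
For each $j\ge1$ and each compact $S\subset Y$ with $\vol_j(S)\le L$,
there is a compact $S'\subset Z$ with $\vol_j(S')\le\vol_j(S)$, such
that every $j$-class on $B$ which vanishes near $S'$ also vanishes near
$S$.
\end{definition}

\subsection{Transfer of metrics}
In the next three lemmas, $L$ and $\eps$ are arbitrary positive
numbers. The proofs are in Appendices \ref{sec:ext} and \ref{sec:pull}.

\begin{lemma}
\label{lem:extend}
Let $Z$ be a subcomplex of a polyhedron $W$. Every cell metric on $Z$
extends to a cell metric on $W$ such that $W\succeq_L Z$ over $W$.
\end{lemma}

\begin{lemma}
\label{lem:pull}
Let $\phi:B\to B'$ be a map of $\pi$-spaces, let $h\in H_n(B;N)$, and
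let $Z$ be a geometric cycle representing $\phi_*h$. Then $h$ is
represented by a geometric cycle $Y$ with $\mass Y\le\mass Z+\eps$ and
$Y\succeq_L Z$ over $B'$.
\end{lemma}

\begin{lemma}
\label{lem:realize}
Let $\phi:X\to B$ be a map of $\pi$-spaces, and let $Z$ be a geometric
cycle representing $\phi_*[X]$. Then $X$ has a piecewise smooth metric,
smooth if $X$ is a manifold, with $\vol_n(X)\le\mass Z+\eps$ and
$X\succeq_L Z$ over $B$.
\end{lemma}

\section{Robust complexes of small volume}
\label{sec:robust}

A union of $d$ disjoint copies of a complex still contains a copy after
$d-1$ cells are removed. The next proposition achieves the same effect,
up to homotopy, with an arbitrarily small fraction of the volume and
with large systoles.

\begin{proposition}
\label{prop:robust}
Let $P$ be a finite simplicial complex of dimension $k\ge1$, and let
$L,\eps>0$. There exist an integer $d\ge1$, a finite $k$-dimensional
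simplicial complex $P'$ with a piecewise flat metric, and a map
$p:P'\to P$ such that:
\begin{enumerate}
\item[(a)] $\vol_k(P')\le\eps d$;
\item[(b)] every class on $P'$ has systole at least $L$;
\item[(c)] for every set $E$ of fewer than $d$ of the $k$-simplices of
$P'$, there is a subcomplex $P'_E$ containing none of them, such that
$P'_E\cap p^{-1}(\sigma)$ is a contractible subcomplex for each closed
simplex $\sigma$ of $P$.
\end{enumerate}
\end{proposition}

\subsection{Construction}
Let $P_1$ be the barycentric subdivision of $P$. Call a vertex of $P_1$
\emph{long} if it is the barycenter of a simplex of dimension at most
$k-2$. A simplex of $P_1$ has at most $k-1$ long vertices. The
remaining vertices, say $s$ in number, span a graph
$\Gamma\subset P_1$.

Lemma~\ref{lem:graph} provides graphs $G$ of arbitrarily large girth,
with $3sd$ vertices and at most $288s^3d$ edges, in which any two
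disjoint sets of $d$ vertices are joined by at least $d$ edges.
Partition the vertices of such a $G$ into sets $G_v$ of size $3d$,
indexed by the vertices $v$ of $\Gamma$. Let $\Gamma'\subset G$ consist
of all the vertices, the edges within each $G_v$, and the edges between
$G_v$ and $G_w$ for adjacent $v,w$. Collapsing each $G_v$ to $v$
defines a simplicial map $p:\Gamma'\to\Gamma$.

The vertices of $P'$ are the long vertices together with those of
$\Gamma'$. Its simplices are the non-empty sets $\alpha\cup\beta$,
where $\alpha$ is a set of long vertices, $\beta$ is empty or a simplex
of $\Gamma'$, and $\alpha\cup p(\beta)$ is a simplex of $P_1$. Thus
$P'$ has dimension at most $k$, each $k$-simplex contains exactly one
edge of $\Gamma'$, and $p$ extends to a simplicial map $P'\to P_1$. For
a subgraph $T\subset\Gamma'$, let $P'(T)$ be the subcomplex formed by
the simplices $\alpha\cup\beta$ with $\beta$ empty or in $T$.

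Let $\Lambda$ and $1/\delta$ be positive integers. Put $\ell_v=\Lambda$
if $v$ is long, and $\ell_v=\delta$ if $v$ is a vertex of $\Gamma'$. We
realize $P'$ as the set of points $x$ of the Euclidean box
$\prod_v[0,\ell_v]$ such that $\{v: x_v\ne0\}$ is a simplex of $P'$ and
$x_v=\ell_v$ for at least one $v$. The barycentric coordinates of $x$
are proportional to the numbers $x_v/\ell_v$. Every simplex is now a
union of faces of the box, and inherits a piecewise flat metric. The
triangulation in the statement of the proposition is any one which
subdivides these faces.

\subsection{Proof of Proposition~\ref{prop:robust}}
Let $C=C(k)$ be the constant of Lemma~\ref{lem:ff} for complexes of
congruent cubes. We first choose $\Lambda>C^2L$, then $\delta$ as
below, and finally $G$, with girth greater than $CL\delta^{-k}$.

\smallskip
(a) Each $k$-simplex $\alpha\cup\beta$ consists of $k+1$ boxes, each of
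volume at most $\delta\Lambda^{k-1}$. There are at most $288s^3d\,|P_1|$
such simplices, where $|P_1|$ is the number of simplices of $P_1$.
Hence (a) holds once $\delta$ is small in terms of $P$, $\Lambda$ and
$\eps$. This choice does not depend on $G$.

\smallskip
(b) Classes of degree greater than $k$ vanish. Let $u$ be a $j$-class
with $j\le k$, and let $\vol_j(S)<L$. Subdivide $P'$ into cubes of side
$\delta$. By Lemma~\ref{lem:ff} and $(*)$, it suffices to show that $u$
vanishes near any union $D$ of $j$-cubes with $\vol_j(D)\le CL$. Such a
union has at most $CL\delta^{-k}$ cubes, each lying in one simplex
$\alpha\cup\beta$. By the choice of girth, $D\subset P'(\Phi)$ for some
\emph{forest} $\Phi\subset\Gamma'$.

Let $\theta$ be the projection to the long coordinates. It maps $P'$ to
a complex $Q$ of dimension at most $k-1$, made of cubes of side
$\Lambda$, and $\vol_j(\theta D)\le CL$. Since $C^2L<\Lambda^j$,
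Lemma~\ref{lem:ff} deforms $\theta D$ into $Q^{(j-1)}$. Coordinates
equal to $0$ or $\Lambda$ do not change during this deformation.
Keeping the other coordinates of the box fixed, we therefore obtain a
deformation of $D$, within $P'(\Phi)$, into
\[
R=P'(\Phi)\cap\theta^{-1}(Q^{(j-1)}).
\]

The part of $R$ over an open cube $c$ of $Q^{(j-1)}$ is a product
$c\times R_c$. If some long coordinate equals $\Lambda$ on $c$, then
$R_c$ is star-shaped about the origin. Otherwise $R_c$ is a subgraph of
$\Phi$. In both cases the components of $R_c$ are contractible. Let
$R_i=R\cap\theta^{-1}(Q^{(i)})$. It follows that
$H^*(R_i,R_{i-1};A)$ is concentrated in degree $i$, for every local
system $A$. Hence $H^j(R;A)=0$. When $j=1$, the components of $R$
itself are contractible. Thus $u$ vanishes on the subpolyhedron $R$,
hence near $R$, and hence near $D$.

\smallskip
(c) Each member of $E$ lies in a unique $k$-simplex $\alpha\cup\beta$.
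Delete the corresponding edges $\beta$ from $G$. Any two disjoint sets
of $d$ vertices are still joined by an edge.

The remaining graph on $G_v$ has a component with at least $d$
vertices. Otherwise some union of components would have between $d$ and
$2d$ vertices, and no edge would join it to its complement in $G_v$.
Choose a spanning tree $T_v$ of such a component. For each edge $vw$ of
$\Gamma$, choose one remaining edge from $T_v$ to $T_w$. Let $T$ be the
union of these trees and edges, and put $P'_E=P'(T)$.

This subcomplex contains no member of $E$. Each point inverse of the
simplicial map $P'(T)\to P_1$ is a point or one of the trees $T_v$. A
simplicial map of finite complexes with contractible point inverses is
a homotopy equivalence \cite{Sm}. Applying this over a closed simplex
of $P$ gives (c). \qed

\section{The cost of a small systole}
\label{sec:cost}

\subsection{Eilenberg-MacLane bundles}
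Let $B_0$ be a $\pi$-space, and let $F$ be a simply connected complex
on which $\pi$ acts cellularly, fixing a vertex. Then
\[
B_0\ltimes F=(\wt B_0\times F)/\pi
\]
is again a $\pi$-space. It is a bundle over $B_0$, and the fixed vertex
defines its \emph{zero section}.

For a $\pi$-module $A$ and $m\ge2$, let $K(A,m)$ be the standard
simplicial model of the Eilenberg-MacLane space. It is functorial in
$A$, and its only cell of dimension less than $m$ is the base point.
The bundle $B_0\ltimes K(A,m)$ carries a tautological class $u$, of
degree $m$ with coefficients in $A$, which vanishes on the zero
section. An equivariant $m$-cocycle on $\wt X$ is the same thing as an
equivariant simplicial map to $K(A,m)$. So every class in $H^m(X;A)$ is
the pullback of $u$ by a section of $X\ltimes K(A,m)$.

\begin{definition}
Let $B=B_0\ltimes K(A,m)$ and $h\in H_n(B;N)$. The \emph{cost}
$V_L(h,t)$ is the infimum of the masses of those geometric cycles
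representing $h$ on which $u$ has systole at least $t$, and every class
coming from $B_0$ has systole at least $L$.
\end{definition}

\begin{proposition}
\label{prop:small}
Let $2\le m\le n-1$, and suppose that $h$ projects to zero in
$H_n(B_0;N)$. Then, for each $L$, we have $V_L(h,t)=o(t)$ as $t\to0$.
\end{proposition}

Put $k=n-m\ge1$. We first isolate the part of $h$ which matters for
small~$t$.

\begin{lemma}
\label{lem:leading}
Let $F$ be $(m-1)$-connected, and let $h\in H_n(B_0\ltimes F;N)$
project to zero in $B_0$. Then $h$ has a \emph{leading term}
$\ell(h)\in H_k(B_0;H_m(F)\otimes N)$, natural in $B_0$ and $F$, with
the following property. Let $y_0$ be a $k$-chain of $B_0$, with
coefficients in the $m$-cycles of $C_*(F;N)$, which induces a cycle
representing $\ell(h)$. Then $h$ is represented by a cycle $y_0+y_1$,
where $y_1$ involves only cells $\sigma\times\tau$ with $\dim\sigma<k$.
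\end{lemma}

\begin{proof}
The zero section splits off from $C_*(B_0\ltimes F;N)$ the double
complex $C_*(B_0;\wt C_*(F;N))$, and $h$ lies in its homology. Filter
by degree in the base. Then $E^1_{i,j}=C_i(B_0;\wt H_j(F;N))$ vanishes
for $j<m$, while $H_m(F;N)=H_m(F)\otimes N$. Let $\ell$ be the edge
homomorphism to $E^2_{k,m}$.

Thus $h$ has a representative of base degree at most $k$, whose
component $y$ of base degree $k$ induces a cycle in the class
$\ell(h)$. We may write $y_0-y=\partial_{B_0}a+\partial_Fb$. Here $a$
has bidegree $(k+1,m)$ and $\partial_Fa=0$, while $b$ has bidegree
$(k,m+1)$. Adding the total boundary of $a+b$ gives the required
representative.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:small}}
\emph{Step 1: lifting the leading term.} Represent $\ell(h)$ by a cycle
$z$, with coefficients in $A\otimes N$, on a finite $k$-dimensional
simplicial complex $P$ mapped to $B_0$. Choose a compact subset of
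$\wt P$ which projects onto $P$. It meets finitely many $k$-simplices.
Their coefficients in $z$ lie in $\sum_{i=1}^cA\otimes\nu_i$, for
certain generators $\nu_1,\dots,\nu_c$ of $N$ with $|\nu_i|\le1$. The
number $c$ is fixed from now on. (For a closed manifold, $c=1$.)

Given $\eps>0$, take $p:P'\to P$ and $d$ from
Proposition~\ref{prop:robust}. Let $\E$ be the finite collection of all
sets $E$ as in part (c). For $E\in\E$, the acyclic carrier theorem
gives an equivariant chain map $C_*(\wt P)\to C_*(\wt P'_E)$ which
sends each simplex to a chain in its preimage. By the same theorem, its
composite with $p$ is equivariantly chain homotopic to the identity.
Let $z_E$ be the image of $z$. This is a cycle in $P'$ which avoids $E$
and represents $\ell(h)$ in $B_0$.

Lift each $k$-simplex $e$ of $P'$ so that $p(\wt e)$ meets the chosen
compact set. Then
\[
z_E=\sum_e\sum_{i=1}^c\wt e\otimes a^E_{e,i}\otimes\nu_i,
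\qquad\text{where $a^E_{e,i}\in A$, and $a^E_{e,i}=0$ if $e\in E$.}
\]

\smallskip
\emph{Step 2: one factor for each $E$.} Let
$B'=B_0\ltimes K(A,m)^{\E}$, with tautological classes $u_E$, and let
$\Delta:B\to B'$ be the diagonal in the fibers. Then
\begin{equation}
\label{eq:decode}
\Delta^*u_E=u\qquad\text{for every }E\in\E.
\end{equation}
Let $F_0$ be a bouquet of triangulated $m$-spheres $\gamma S_{e,i}$,
$\gamma\in\pi$, freely permuted by $\pi$. Define an equivariant based
map $F_0\to K(A,m)^\E$ as follows. On $S_{e,i}$, its $E$-th coordinate
represents $a^E_{e,i}\in\pi_m(K(A,m))$, and is \emph{constant} if
$e\in E$.

Let $W_\infty$ and $F$ be the singular complexes, with one cell for
each singular simplex, of the mapping cylinders of $P'\to B_0$ and
$F_0\to K(A,m)^\E$. They contain $P'$ and $F_0$ as subcomplexes, and
$W_\infty\ltimes F\to B'$ is a homotopy equivalence. The chain
\[
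y_0=\sum_e\sum_{i=1}^c(\wt e\times S_{e,i})\otimes\nu_i
\]
induces the cycle $(z_E)_{E\in\E}$, with coefficients in
$A^\E\otimes N$, which represents $\ell(\Delta_*h)$. By
Lemma~\ref{lem:leading}, the class $\Delta_*h$ is represented by
$y_0+y_1$, where $y_1$ lies over the $(k-1)$-skeleton of $W_\infty$.
Let $Z\subset W_\infty\ltimes F$ be a finite subcomplex carrying this
cycle. Let $W\subset W_\infty$ be a finite subcomplex containing $P'$
and the projection $\pr(Z)$.

\smallskip
\emph{Step 3: the metric.} Extend the metric of $P'$ to a cell metric
$g_W$ on $W$, by Lemma~\ref{lem:extend}. By
Proposition~\ref{prop:robust}(b), every class on $W$ has systole at
least $L$.

Give $F_0$ an invariant metric in which each sphere has unit
$m$-volume. Give $Z_0=Z\cap(W_\infty\ltimes F_0)$ the product of this
metric with $g_W$. We claim that if $S\subset Z_0$ is compact and
$\vol_m(S)<d$, then \emph{some} $u_E$ vanishes near $S$.

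Indeed, the projection $Z_0\to F_0/\pi=\bigvee S_{e,i}$ does not
increase $m$-volume. So the image of $S$ contains fewer than $d$ of the
spheres $S_{e,i}$. Let $E\in\E$ be the set of their indices $e$. In
each sphere with $e\notin E$, choose a point, other than the base
point, which the image misses. The complement in $W_\infty\ltimes F_0$
of the preimages of these points is a neighborhood of $S$. It
deformation retracts onto the sub-bundle formed by the spheres with
$e\in E$. There the $E$-th coordinate is constant, so $u_E$ vanishes.
This proves the claim.

By Lemma~\ref{lem:extend}, the metric of $Z_0$ extends to a cell metric
$g^*$ on $Z$ for which the claim holds for all compact $S\subset Z$
with $\vol_m(S)<d$. For $\lambda>0$, put
\[
g_\lambda=\pr^*g_W+\lambda^2g^*,\qquad t=d\lambda^m.
\]
Since $g_\lambda\ge\pr^*g_W$, all classes coming from $B_0$ have
systole at least $L$. Since $g_\lambda\ge\lambda^2g^*$, some $u_E$
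vanishes near any given compact set of $m$-volume less than $t$. Apply
Lemma~\ref{lem:pull} to $\Delta$, with $\max(L,t)$ in place of $L$. In
view of \eqref{eq:decode}, we obtain
$V_L(h,t)\le\mass(Z,g_\lambda)$.

\smallskip
\emph{Step 4: the mass.} Let $\lambda\to0$, keeping everything else
fixed. The volume of $e\times S_{e,i}$ is
$(1+\lambda^2)^{k/2}\lambda^m\vol_k(e)$. On an $n$-cell of $y_1$, the
form $\pr^*g_W$ has rank at most $k-1$, so that cell has volume
$O(\lambda^{m+1})$. Therefore
\[
\mass(Z,g_\lambda)\le c\,\lambda^m\vol_k(P')+O(\lambda^{m+1})
\le c\,\eps t+o(t).
\]
Thus $\limsup_{t\to0}V_L(h,t)/t\le c\,\eps$. Since $c$ does not depend
on $\eps$, the proposition follows. \qed

\section{Doubling procedure}
\label{sec:doubling}

Let $K_i=K(A_i,m_i)$ for $1\le i\le r$, where $2\le m_i\le n-1$, and
let
\[
B=X\ltimes(K_1\times\dots\times K_r).
\]
Let $\rho_i:B\to B$ send the $i$-th coordinate to the base point. These
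maps are commuting idempotents. We call $h\in H_n(B;N)$ \emph{reduced}
if $\rho_{i*}h=0$ for every $i$. To define the cost of $h$, we regard
$B$ as $B_0\ltimes K_r$, where $B_0$ is formed from the first $r-1$
factors.

\begin{proposition}
\label{prop:zero}
If $r\ge1$ and $h$ is reduced, then $V_L(h,t)=0$ for all $L$ and $t$.
\end{proposition}

\begin{proof}
We use downward induction on $r$, for all choices of the factors at
once. The reduced classes form the homology of the direct summand of
$C_*(B;N)$ spanned by the cells of positive dimension in every $K_i$.
These cells have dimension at least $2r$. Hence $h=0$ if $2r>n$.

For the inductive step, repeat the last factor. Let $B^+=B\ltimes K_r$,
and let $u',u''$ be the tautological classes of the two copies of
$K_r$. Consider the maps $\Delta,\iota',\iota'':B\to B^+$ which send
the last coordinate $x$ to $(x,x)$, $(x,*)$ and $(*,x)$, respectively.
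The class
\[
h^+=\Delta_*h-\iota'_*h-\iota''_*h
\]
is reduced. Indeed, for $i<r$ the map $\rho_i$ commutes with all three
maps. For $i=r$ we have $\rho_r\Delta=\rho_r\iota''$ and
$\rho_r\iota'=\iota'\rho_r$. The case $i=r+1$ is symmetric. By
induction, $h^+$ is represented by a geometric cycle $Z^+$ of
arbitrarily small mass, on which $u'$, $u''$ and all classes coming
from $B_0$ have systole at least $\max(L,2t)$.

Let $Z$ be any geometric cycle allowed in the definition of $V_L(h,t)$.
Then $\Delta_*h$ is represented by the disjoint union
$\iota'Z\sqcup\iota''Z\sqcup Z^+$, on which all classes from $B_0$ have
systole at least $L$. Let $S$ be a compact subset of this union with
$\vol_{m_r}(S)<2t$. It meets one of the two copies of $Z$, say
$\iota'Z$, in a set of volume less than $t$. Then $u'$ vanishes near
$S\cap\iota'Z$. It also vanishes near $S\cap Z^+$, and on all of
$\iota''Z$. Thus at least one of $u'$, $u''$ vanishes near $S$.

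Both classes pull back to $u$ under $\Delta$. Lemma~\ref{lem:pull}
therefore gives
\[
V_L(h,2t)\le 2\,V_L(h,t).
\]
It follows that $V_L(h,t)\le2^iV_L(h,2^{-i}t)$ for all $i$. Since
$\rho_{r*}h=0$, the class $h$ projects to zero in $B_0$. By
Proposition~\ref{prop:small}, the right-hand side tends to zero as
$i\to\infty$.
\end{proof}

\begin{remark}
The assumption $m<n$ gives $k\ge1$ in Proposition~\ref{prop:robust}.
The assumption $m\ge2$ makes the fibers simply connected. For $m=1$,
the diagonal maps would not be surjective on fundamental groups, and
Lemma~\ref{lem:pull} would not apply to them. This is why the argument
does not contradict Gromov's inequality.
\end{remark}

\section{Freedom in all dimensions}
\label{sec:proofs}

\subsection{Universal classes}
Let $A_m=C_m(\wt X)/\partial C_{m+1}(\wt X)$. The quotient map
$C_m(\wt X)\to A_m$ is a cocycle, and defines a class
$v_m\in H^m(X;A_m)$. Let $A$ be any $\pi$-module. An $m$-cocycle with
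values in $A$ is a module homomorphism $A_m\to A$. So every class in
$H^m(X;A)$ is obtained from $v_m$ by a change of coefficients.
Moreover, evaluation of $v_m$ is the inclusion
\[
H_m(X;A)\subset C_m(X;A)/\partial C_{m+1}(X;A)=A_m\otimes_\pi A.
\]
Consequently, if $v_m$ vanishes on $U$, then both maps in
Theorem~\ref{thm:main}(c) are zero for every $A$.

\subsection{Proof of Theorem~\ref{thm:main}}
If $\pi\ne1$, we may assume that $L\ge\pisys_1(g_0)$. For
$I\subset\{2,\dots,n-1\}$, put $B_I=X\ltimes\prod_{m\in I}K(A_m,m)$.
Let $B$ be the largest of these spaces, with tautological classes
$u_m$. It contains the others. Choose a section $\phi:X\to B$ with
$\phi^*u_m=v_m$ for all $m$. Expanding the identity as
$\prod_m(\rho_{m*}+(1-\rho_{m*}))$, we write
\[
\phi_*[X]=\sum\nolimits_I h_I,
\]
where $h_I$ is the image of a reduced class of $B_I$.

The class $h_\emptyset$ is the image of $[X]$ under the zero section.
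It is represented by $(X,g_0)$, with mass at most $\vol_n(g_0)$. On
this cycle all the $u_m$ vanish, and the universal covering has systole
$\pisys_1(g_0)$, by Lemma~\ref{lem:cover}.

For $I\ne\emptyset$, Proposition~\ref{prop:zero} represents $h_I$ by a
geometric cycle in $B_I$ of arbitrarily small mass. On it, the
universal covering and the classes $u_m$ with $m\in I$ have systole at
least $L$. The other $u_m$ vanish on $B_I$.

Apply Lemma~\ref{lem:realize} to the disjoint union of these cycles. We
obtain a metric $g$ on $X$ of volume at most $\vol_n(g_0)+\eps$. The
universal covering has systole at least $\pisys_1(g_0)$, which gives
(b). Every $v_m$ has systole at least $L$, which gives (c). \qed

\subsection{Consequences}
Theorem~\ref{thm:free} follows by applying Theorem~\ref{thm:main} to
each component of $X$, with $L=1$ and a metric $g_0$ of small volume.

\begin{proof}[Proof of Corollary~\ref{cor:products}]
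Fix $g_0$ with $\pisys_1(g_0)\ge1$, take $\eps=1$, and let
$L\to\infty$. The volume stays bounded, and $\sys_m(g;A)\ge L$ for
$2\le m\le n-1$. By Lemma~\ref{lem:cover}, a $1$-cycle whose support
has length less than $1$ lifts to $\wt X$, where it bounds. Hence
$\sys_1(g;A)\ge1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:absolute}]
We may take the neighborhood $U$ in Theorem~\ref{thm:main}(c) to be a
polyhedron. By Lemma~\ref{lem:ff}, the set $S$ deforms into $U^{(m)}$.
The pair $(X,X^{(m-1)})$ is $(m-1)$-connected. For $m\ge3$, the primary
obstruction to deforming the identity of $X$ into $X^{(m-1)}$ lies in
$H^m(X;\pi_m(X,X^{(m-1)}))$, with local coefficients; see
\cite[Chapter~VI]{Wh}. Its restriction to $U^{(m)}$ is zero, and on a
complex of dimension $m$ there is no further obstruction. If $m=2$ and
$X$ is simply connected, use a vertex in place of $X^{(1)}$.
\end{proof}

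\appendix

\section{Deforming sets and extending metrics}
\label{sec:ext}

We need the deformation theorem of Federer and Fleming \cite{FF} in the
following form.

\begin{lemma}
\label{lem:ff}
Let $W$ be a polyhedron with a cell metric, and $Z$ a subcomplex,
possibly empty. Let $S\subset W$ be compact, with $\vol_j(S)<\infty$,
and put $v=\vol_j(S\setminus Z)$. Then $S$ can be deformed, without any
point leaving a closed cell, into $S'\cup D\cup W^{(j-1)}$, where
$S'\subset Z$ is compact, $D$ is a union of closed $j$-cells, and
\[
\vol_j(S')\le\vol_j(S\cap Z)+Cv,\qquad \vol_j(D)\le Cv.
\]
The constant $C$ depends only on $W$ and its metric. For a complex of
Euclidean cubes of equal side, it depends only on $\dim W$.
\end{lemma}

\begin{proof}
Treat the open cells $\tau\not\subset Z$ with $\dim\tau>j$ in order of
decreasing dimension. Fix a ball well inside $\tau$. Almost every point
$a$ of this ball lies outside the current set $S$. Radial projection
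from $a$ to $\partial\tau$ has local Lipschitz constant at most
$C_1/|x-a|$ at $x$. So the image of $S\cap\tau$ has $j$-volume at most
\[
C_1^j\int_{S\cap\tau}|x-a|^{-j}\,d\vol_j(x).
\]
Since $j<\dim\tau$, the average of this over $a$ is at most
$C_2\vol_j(S\cap\tau)$. Project from a point $a\notin S$ which does no
worse than the average. Each dimension then multiplies the volume of
the moving part by at most $C_2$.

Finally, in each $j$-cell outside $Z$ which is not entirely covered,
project from an uncovered point. Let $D$ be the union of the other
$j$-cells outside $Z$, and let $S'$ be the part of the resulting set in
$Z$. The constants depend only on the shapes of the individual cells
and their faces, and are unchanged by scaling.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extend}]
Extend the metric to $W$ in any way, and let $C$ be the constant of
Lemma~\ref{lem:ff}. Then multiply lengths by $\Lambda\ge\max(C,1)$ in
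all cells outside $Z$. Let $\vol_j(S)\le L$ in the new metric. Apply
Lemma~\ref{lem:ff} in the old one, where the volume of $S\setminus Z$
is smaller by the factor $\Lambda^{-j}$. We obtain
$\vol_j(S')\le\vol_j(S)$. The old volume of $D$ is at most
$CL/\Lambda$, so $D$ is empty if $\Lambda$ is large. Now use $(*)$.
\end{proof}

\section{Pulling back geometric cycles}
\label{sec:pull}

Both proofs rest on cancelling redundant preimages of $n$-cells. For
maps from manifolds this is Hopf's trick, as used by Babenko and
M.~Brunnbauer; see \cite[\S2]{Br}.

We begin with a remark. Suppose that cycles on two polyhedra are
homologous in a space $B$. Then, after subdivision, the polyhedra are
disjoint subcomplexes of a finite connected simplicial complex $W$,
mapped to $B$, in which the cycles are already homologous. To see this,
triangulate them, and subdivide a large enough finite part of the
singular complex of the mapping cylinder. Subdivision does not change
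mass.

\begin{proof}[Proof of Lemma~\ref{lem:pull}]
Represent $h$ by a cycle $y$ on a finite simplicial complex $Y$ mapped
to $B$. Take $W\supset Y\sqcup Z$ over $B'$, with $y-z=\partial b$, and
let $f:Y\to W$ be the inclusion. We shall enlarge $Y$, each time
extending three pieces of data: the map $f$, the map $Y\to B$, and a
homotopy between the two resulting maps $Y\to B'$. The homotopy
identifies the two coefficient systems on $Y$. We change $y$ only by
boundaries, so it continues to represent $h$.

For each $(n+1)$-simplex occurring in $b$, add a disjoint copy of it to
$Y$, and subtract from $y$ the boundary of the corresponding term. The
data extend, since a simplex is contractible. Now $f_*y=z$ as chains.

Suppose that two $n$-simplices $\sigma,\sigma'$ occurring in $y$ are
mapped onto the same simplex $\tau$. Attach $\tau\times[0,1]$ to $Y$
along $\sigma$ and $\sigma'$, and let $f$ be the projection on it. Up
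to homotopy we have attached an arc. Since $\phi$ is surjective on
fundamental groups, the data extend. Adding to $y$ the boundary of this
prism, with a suitable coefficient, removes $\sigma$ and changes the
coefficient of $\sigma'$. The other cells introduced are mapped into
$W^{(n-1)}$, and $f_*y$ is unchanged. After finitely many steps, each
$n$-simplex $\tau$ of $W$ is the image of at most one cell of $y$. The
coefficient of that cell has norm $|z_\tau|$.

Give $W$ the metric $g$ of Lemma~\ref{lem:extend}. Give $Y$ the cell
metric $f^*g+\eta g_1$, where $g_1$ is arbitrary. As $\eta\to0$, the
mass of $Y$ tends to that of $Z$. The map $f$ takes open cells to open
cells without increasing lengths, so $\vol_j(f(S))\le\vol_j(S)$. A
class on $B'$ which vanishes near $f(S)$ vanishes near $S$. Hence
$Y\succeq_LZ$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:realize}]
Take a finite connected simplicial complex $W\supset Z$ over $B$, and a
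cellular map $f:X\to W$ lifting $\phi$ up to homotopy, with $f_*[X]$
homologous to $z$. Each generator of $\pi_1(W)$ differs from an element
of $f_*\pi$ by a loop which is contractible in $B$. After attaching
$2$-cells along these loops, we may assume that $f$ is an isomorphism
on fundamental groups.

The group $\Hom_\pi(C_n(\wt X),C_n(\wt W))=C_n(W;C^n_c(\wt X))$ maps
onto $C_n(W;N)$. The kernel consists of the homomorphisms $b\partial$,
and the chain map $f_\#$ goes to $f_*[X]$. Write each $z_\tau$ as a sum
of $|z_\tau|$ generators. This lifts $z$ to a homomorphism $\zeta$ such
that, as $\sigma$ runs over the $n$-simplices of $X$, the chains
$\zeta(\wt\sigma)$ contain altogether $|z_\tau|$ terms lying over
$\tau$. Since $z$ is homologous to $f_*[X]$, we have
\[
\zeta=f_\#+b\partial+\partial a
\]
for equivariant homomorphisms $b:C_{n-1}(\wt X)\to C_n(\wt W)$ and
$a:C_n(\wt X)\to C_{n+1}(\wt W)$.

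As $n\ge3$, the Hurewicz theorem gives
$C_n(\wt W)=\pi_n(W^{(n)},W^{(n-1)})$. So we can move each
$(n-1)$-simplex of $X$, relative to its boundary, by a homotopy which
ends in $W^{(n-1)}$ and sweeps out any prescribed $n$-chain. Extending
these homotopies over $X$ within $W^{(n)}$, we change $f_\#$ by
$b\partial$. Next, add to each $n$-simplex the boundaries of suitable
$(n+1)$-simplices, which are null-homotopic in $W$. This changes $f_\#$
by $\partial a$. We may thus assume that $f_\#=\zeta$.

By the same identification, $f|_\sigma$ is homotopic, relative to
$\partial\sigma$, to a map of the following kind. It takes disjoint
small simplices, one for each term of $\zeta(\wt\sigma)$, affinely onto
the corresponding $n$-simplices of $W$, and takes the rest of $\sigma$
into $W^{(n-1)}$. Relative simplicial approximation outside the small
simplices makes $f$ piecewise linear, hence simplicial after
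subdivision.

Give $W$ the metric $g$ of Lemma~\ref{lem:extend}. The semi-definite
forms $f^*g$ have total $n$-volume $\mass Z$. Choose a piecewise smooth
metric $g_1$ on $X$, smooth if $X$ is a manifold, which dominates
$f^*g$ on every simplex. Let $\chi:X\to[0,1]$ be smooth, with compact
support in the union of the open $n$-simplices. For $\eta>0$, the
metric
\[
\chi\,f^*g+(1-\chi+\eta)\,g_1
\]
is of the required kind, and dominates $f^*g$ on every simplex. As in
the previous proof, $X\succeq_LZ$. Its volume tends to $\mass Z$ as
$\eta\to0$ and $\chi\to1$ almost everywhere.
\end{proof}

\section{Graphs of large girth}
\label{sec:graphs}

The following is a form of P.~Erd\H{o}s's construction \cite{Er}.

\begin{lemma}
\label{lem:graph}
Let $s$ and $\gamma$ be positive integers. For all large $d$ there is a
graph with $3sd$ vertices, at most $288s^3d$ edges, and no cycle of
length at most $\gamma$, in which any two disjoint sets of $d$ vertices
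are joined by at least $d$ edges.
\end{lemma}

\begin{proof}
Join each pair of vertices independently with probability $32s/d$. The
expected number of edges is at most $144s^3d$. So the bound on the
number of edges holds with probability at least $1/2$.

The number of edges between two given disjoint sets of $d$ vertices has
mean $32sd$. By Chernoff's inequality, it is less than $16sd$ with
probability at most $e^{-4sd}$. There are at most $27^{sd}$ such pairs
of sets, and $27<e^4$. So, with probability tending to $1$, every pair
is joined by at least $16sd$ edges.

The expected number of cycles of length at most $\gamma$ is at most
$\sum_{i\le\gamma}(96s^2)^i$, which does not depend on $d$. With
probability tending to $1$, there are at most $d$ of them. Take a graph
with all three properties, and delete one edge from each short cycle.
\end{proof}

\end{document}
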